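\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,theorem,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\DeclareMathOperator{\Res}{Res}
\newcommand{\dem}{\noindent\emph{\underline{Proof} :\;}}
\newcommand{\findem}{\hfill$\square$\par\medskip}
\newcommand{\A}{\mathcal A}
\newcommand{\M}{\mathcal M}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}

\begin{document}
\title{Tate curves and a diophantine definition\\ of the ring of $p$-adic entire functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section*{Introduction}
The aim of this paper is to prove that the $p$-adic entire functions form a diophantine subset of the field of $p$-adic meromorphic functions.

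Let $K$ be a complete valued field containing $\Q_p$, for instance $\Q_p$ or $\mathbf C_p$. Let $\A_K$ be the ring of power series in $z$ over $K$ with infinite radius of convergence, and let $\M_K$ be its field of fractions. We will construct a finite system of polynomial equations
\[P_i(f,g_1,\dots,g_N)=0,\]
with coefficients in $\Z$ and depending neither on $p$ nor on $K$, which can be solved in $\M_K$ exactly when $f$ belongs to $\A_K$ (theorem~(\ref{main})).

The model for this problem is the question whether $\Z$ is diophantine in $\Q$. There, J.~Robinson found a first order definition~\cite{rob1} and Koenigsmann a universal one~\cite{koe}, but an existential one would contradict a conjecture of Mazur~\cite{maz}. For polynomials the answer is negative: Koll\'ar proved in~\cite{kol} that $k[z]$ is not diophantine in $k(z)$ when $k$ is an uncountable large field of characteristic $0$, and our fields $K$ are of this kind. Entire functions thus behave in the opposite way.

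The closest earlier results concern Hilbert's tenth problem (see~\cite{pz} for a survey). Lipshitz and Pheidas, extending the work of Denef on polynomials~\cite{den}, showed in~\cite{lp} that it is unsolvable for the ring of $p$-adic entire functions. Vidaux obtained in~\cite{vid} the same conclusion for the field, after adding to the language a predicate for the functions that vanish at $0$. Our theorem excludes poles at all points at once, and uses only the field operations. In particular it makes this predicate diophantine (corollary~(\ref{hten})). It also holds in any number of variables (corollary~(\ref{several})).

\medskip
After some reminders, we will give a criterion for the absence of poles (proposition~(\ref{criterion})). The uniformization of a Tate curve provides a meromorphic function $\wp$ on the affine line which satisfies an equation $(z^2-4)\wp'^2=F(\wp)$, with $F$ a cubic. For nonconstant $f$, the composite $\wp\circ f$ is meromorphic only if $f$ is entire. We will see that $f$ is already forced to be entire if some solution of $(f^2-4)y^2=F(x)$ has the value and the derivative expected of $\wp\circ f$ at the simple zeros of $f-3,\dots,f-11$. The proof is a ramification count in the style of Nevanlinna.

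It then remains to express by equations a regularity condition at infinitely many points. As in J.~Robinson's definition of $\Z_p$ in $\Q_p$~\cite{rob2}, this reduces to the parity of an order of vanishing. We will force this parity with the quartics that occur in a $2$-descent on twisted elliptic curves. The main difficulty is to prove that the resulting equations have a solution when they should (theorem~(\ref{parity})).

We will obtain that solution by gluing local maps from a hyperelliptic curve of infinite genus to a Tate curve. The local maps come from products $\prod(z-b_j)^{c_j}$ with $\sum c_j=0$, which are close to $1$ away from the $b_j$. The conditions for gluing are linear in the exponents. They can be solved with $c_j\in\Z_p$, whereas the maps make sense only for $c_j\in\Z$. But there are more exponents than conditions, so that the exponents can be moved to nearby integers one after the other, the later ones absorbing the error. The inequality that makes this count precise is an ultrametric version of the sampling theorems of Beurling (see~\cite{seip}), and it is proved in the appendix (proposition~(\ref{sampling})).

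The density of $\Z$ in $\Z_p$ is essential here. We obtain no definition of the entire functions over $\mathbf C$ or over $\mathbf C((t))$.

\section{Meromorphic functions and diophantine sets}
\subsection{Definitions}
We normalize the absolute value by $|p|=1/p$. Points, zeros and poles are always taken in a completed algebraic closure of the base field.

We will use the following standard facts (see~\cite{che} and~\cite{fvdp}). The Gauss norm $|\sum a_kz^k|_r=\max|a_k|r^k$ extends multiplicatively to $\M_K$, and $|f'|_r\leq|f|_r/r$. If $f$ is entire and nonzero, $\log|f|_r$ is a convex piecewise affine function of $\log r$, whose right slope is the number $N(f,r)$ of zeros in $|z|\leq r$. In particular an entire function with $|f|_r\to0$ as $r\to\infty$ is zero. A nonzero entire function is a product $cz^k\prod(1-z/a)$. Every meromorphic function on the affine line is the quotient of two entire functions without common zero.

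A point will be called \emph{odd} for a meromorphic function if the order of the function at this point is odd. An element of $\M_K^*$ with no odd point is the product of a constant and a square.

\begin{dfn}
A subset of $\M_K^n$ is \emph{diophantine} if it is a projection of the set of solutions in $\M_K$ of a finite system of polynomial equations with coefficients in $\Z$.
\end{dfn}
Finite unions, finite intersections and projections of diophantine sets are diophantine, and so is the condition $f\neq0$. None of the systems that we write will depend on $p$ or $K$.

\begin{lem}\label{quad}
Let $F\in K[T]$ be a separable cubic and let $x\in\M_K$ with $F(x)\neq0$. The poles of $x'^2/F(x)$ are simple and are odd points of $F(x)$. Moreover $|x'^2/F(x)|_r=O(r^{-2})$.
\end{lem}
\dem We may assume that $x$ is not constant and that the roots $e_1,e_2,e_3$ of $F$ are in $K$. A pole can occur only where $x$ takes one of the values $e_i,\infty$. If it does so with multiplicity $k$, the order of $x'^2/F(x)$ is $k-2$, and for $k=1$ the order of $F(x)$ is $1$ or $-3$. For the estimate, $|x'|_r\leq|x-e_i|_r/r$ for each $i$, and the largest of the $|x-e_i|_r$ is at least $|e_1-e_2|$.\findem

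The following consequence is well known; it rests on a case of Berkovich's Picard theorem~\cite[th. 4.5.1]{berk}.
\begin{cor}\label{const}
$K$ is diophantine in $\M_K$.
\end{cor}
\dem If $y^2=x^3-x$ and $y\neq0$, then $x'^2/y^2$ is entire and its norm tends to $0$. Thus $x$ and $y$ are constant. By Hensel's lemma every $y\in K$ with $0<|y|<1$ occurs. So $K^*$ is the set of quotients of two such $y$.\findem

\subsection{Reminder on Tate curves}\label{tate}
Let $\varpi\in\Q_p$ with $0<|\varpi|<1$, let $q=\varpi^2$, and let $E_q=\mathbf G_m/q^{\Z}$ be the Tate curve (see~\cite[ch. 5]{fvdp}). The function
\[\theta(u)=(1-u)\prod_{n\geq1}(1-q^nu)(1-q^n/u)\]
satisfies $\theta(qu)=\theta(1/u)=-\theta(u)/u$. Put
\[\Theta_q(u)=\theta(-u)/\theta(u),\qquad X_q=\Theta_q^2,\qquad Y_q=u\,dX_q/du,\qquad\alpha_q=X_q(\varpi).\]
Then $X_q$ is a function of degree $2$ on $E_q$, invariant under $u\mapsto1/u$. It is ramified at the $2$-torsion points $1,-1,\varpi,-\varpi$, where it takes the distinct values $\infty,0,\alpha_q,\alpha_q^{-1}$. We call these the \emph{branch values}. The pair $(X_q,Y_q)$ identifies $E_q$ with the cubic curve $Y^2=F_q(X)$, where $F_q\in\Q_p[T]$ is a constant multiple of $T(T-\alpha_q)(T-\alpha_q^{-1})$. The product formula shows that
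\begin{equation}\label{normone}
|X_q(u)|=1\quad\text{if }|u|\notin|q|^{\Z}.
\end{equation}

\begin{lem}\label{fold}
Let $v,\eta\in\Q_p^*$ and let $c$ be a nonzero integer with $v^2\eta^c\in q^{\Z}$. There is $\Phi\in\M_{\Q_p}$ such that
\[\Phi(\xi+\eta/\xi)=X_q(v\xi^c).\]
At the two points $\pm2\sqrt\eta$, it takes a branch value with multiplicity $1$. At any other point where it takes a branch value, the multiplicity is $2$. If $v^2\eta^c\in q^{2\Z}$, its values at $\pm2\sqrt\eta$ belong to $\{0,\infty\}$.
\end{lem}
\dem The involution $\xi\mapsto\eta/\xi$ changes $v\xi^c$ into its inverse modulo $q^{\Z}$. So $X_q(v\xi^c)$ descends along the double covering $\xi\mapsto\xi+\eta/\xi$ of the affine line. This covering is ramified only at $\xi=\pm\sqrt\eta$, where $(v\xi^c)^2=v^2\eta^c$, and the map $\xi\mapsto v\xi^c$ is \'etale. The assertions follow.\findem

\section{A criterion for the absence of poles}
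\subsection{First order conditions at nine values}
\begin{prop}\label{criterion}
Let $F\in K[T]$ be a separable cubic. For $k=3,\dots,11$, let $\beta_k,\beta'_k\in K$ satisfy $(k^2-4)\beta_k'^2=F(\beta_k)\neq0$. Let $f,x,y\in\M_K$, with $f$ nonconstant, $y\neq0$ and
\[(f^2-4)y^2=F(x).\]
Assume that, for every $k$, the function $x-\beta_k-\beta'_k(f-k)$ vanishes to order at least $2$ at every simple zero of $f-k$. Then $f$ is entire.
\end{prop}
\dem Write $f=f_1/f_0$, with $f_0,f_1$ entire and without common zero. Put $\mu(r)=\max(|f_0|_r,|f_1|_r)$ and
\[\omega=f_1'f_0-f_1f_0',\qquad\Pi=\prod_{k=3}^{11}(f_1-kf_0),\qquad\Psi=f_0^2(f_1^2-4f_0^2)\frac{x'^2}{F(x)}-\omega^2.\]
The odd points of $F(x)$ are zeros of $f_1^2-4f_0^2$. By lemma~(\ref{quad}), $\Psi$ is entire and $|\Psi|_r=O(\mu(r)^4r^{-2})$. One also has $|\omega|_r\leq\mu(r)^2/r$.

The factors of $\Pi$ have no common zero. At a simple zero of $f_1-kf_0$, the assumption gives $x'^2/F(x)=f'^2/(k^2-4)$, so that $\Psi$ vanishes. At a zero of order $e\geq2$, $\omega^2$ has order $2e-2\geq e$. Thus $\omega^2\Psi/\Pi$ is entire.

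Both $f_0$ and $f_1$ are fixed linear combinations of any two factors of $\Pi$. So, for each $r$, at least eight factors have norm at least a fixed positive multiple of $\mu(r)$. The norm of the ninth is bounded below for $r\geq1$. Therefore $|\omega^2\Psi/\Pi|_r=O(r^{-4})$. Since $\omega\neq0$, one gets $\Psi=0$, that is
\[\frac{f'^2}{f^2-4}=\frac{x'^2}{F(x)}.\]
A pole of $f$ would be a double pole of the left side, and the right side has none.\findem

\subsection{Equations that force an even order}
\begin{dfn}\label{relation}
For $g,s\in\M_K$, we write $\mathcal R(g,s)$ if there are polynomials $a_0,\dots,a_3\in K[T]$ of degree at most $4$ with a simple root at $0$, constants $\lambda,\lambda_0,\dots,\lambda_3\in K^*$, and $h_0,\dots,h_3,w\in\M_K$ with $w\neq0$, such that
\[s\prod_{j=0}^3\big(a_j(g)h_j^2-1\big)\big(a_j(g)h_j^2-\lambda_j\big)=\lambda w^2.\]
\end{dfn}
By corollary~(\ref{const}), $\mathcal R$ is diophantine.

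\begin{lem}\label{regular}
If $\mathcal R(g,1+gt^2)$ holds, then $t$ has no pole at any simple zero of $g$.
\end{lem}
\dem At such a point, $a_j(g)h_j^2$ has odd order, unless it is the zero function. So the two factors of index $j$ have the same order, and $1+gt^2$ has even order. If $t$ had a pole, this order would be odd.\findem

\section{Gluing of maps to a Tate curve}
In this section all functions are defined over $\Q_p$. Our goal is the following partial converse of lemma~(\ref{regular}).

\begin{thm}\label{parity}
Let $s\in\M_{\Q_p}$ and let $W\in\A_{\Q_p}$ have infinitely many zeros. Assume that $s(0)=W(0)=1$, that $S=sW^2$ is entire, and that:
\begin{enumerate}[(a)]
\item for large odd $n$, $W$ has no zero on the circle $|z|=p^n$, and the supremum of $|s-1|$ on this circle tends to $0$ when $n\to\infty$;
\item for some constant $A$ and all integers $n,k\geq0$,
\[N(W,p^{n+k})-N(W,p^n)\leq\frac k{4p}+A.\]
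\end{enumerate}
Then $\mathcal R(z,s)$ holds in $\M_{\Q_p}$.
\end{thm}

We will construct four functions $x_0,\dots,x_3$ such that $sx_0x_1x_2x_3$ has no odd point. At the start, $x_1,x_2,x_3$ are given by lemma~(\ref{fold}), and some of their double poles lie in close triples $b_1,b_2,b_3$. Near such a triple, $x_0$ is modeled on $X_q(\prod(z-b_j)^{c_j})$. We will replace the essential singularity of this function at $b_j$ by two odd points, and split the double pole of $x_j$ into the same two points.

\subsection{Preliminaries}\label{prelim}
Fix a positive integer $n_0\equiv1\pmod{2p}$ such that, for odd $n\geq n_0$, $W$ has no zero and $|s-1|\leq p^{-3}$ on $|z|=p^n$. For $m\geq1$, put
\[n_m=n_0+2pm,\qquad z_m=p^{n_m}+p^{-n_m}-2,\qquad R_m=|z_m|=p^{n_m},\qquad r_m=R_m/p.\]
Put $z_0=0$ and $R_0=1$, and fix $r_0\leq1$ in $p^{\Z}$ such that $W$ has no zero and $|s-1|\leq p^{-3}$ on $|z|\leq r_0$. For $\nu\geq0$, let
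\[\Delta_\nu=\{|z-z_\nu|\leq r_\nu\},\qquad C_\nu=\{|z-z_\nu|=r_\nu\},\qquad\Omega=\{|z-z_\nu|\geq r_\nu\text{ for all }\nu\}.\]
The disjoint discs $\Delta_\nu$ and $\Omega$ form an admissible covering of the affine line, and $\Omega\cap\Delta_\nu=C_\nu$. On $\Delta_\nu$, the function $S$ has the invertible square root $\sqrt S=W\sqrt s$, where $\sqrt s$ is given by the binomial series.

For an analytic function $\phi=\sum\phi_k(z-z_\nu)^k$ on $C_\nu$, let $\|\phi\|_\nu$ be its supremum norm, $\phi^-$ the sum of its terms with $k<0$, and $\Res_\nu\phi=\phi_{-1}$. Then $|\Res_\nu\phi|\leq r_\nu\|\phi\|_\nu$, and $|\phi^-|\leq\|\phi\|_\nu$ on $|z-z_\nu|\geq r_\nu$. For $G$ analytic on $\Omega$, put
\[\|G\|_S=\sup_\Omega|G^2S|^{1/2}.\]
By the maximum principle, the supremum of an analytic function $\phi$ on $\Omega\cap\{|z|\leq R_m\}$, $m\geq1$, is the largest of $|\phi|_{R_m},\|\phi\|_0,\dots,\|\phi\|_m$.

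A point $b$ will be called \emph{central} in $\Delta_\nu$ if $|b-z_\nu|\leq p^{-3}r_\nu$. For central $b\in\Q_p$, put $\Lambda_b=\log\frac{z-b}{z-z_\nu}$ on $C_\nu$. Then $\|\Lambda_b-\Lambda_{b'}\|_\nu=|b-b'|/r_\nu$.

A polynomial $D$ is \emph{adapted} to $\Delta_\nu$ if it is monic of even degree $2d\leq6$ and its roots are central. On $|z-z_\nu|\geq r_\nu$ it has a square root $\sqrt D=(z-z_\nu)^d(1+\cdots)$, of absolute value $|z-z_\nu|^d$.

\subsection{A linear gluing problem}
\begin{prop}\label{linear}
For every $n\geq0$ there is a constant $A_n$, depending only on $n$ and on the data fixed above, with the following property.

Let $D_\nu$ be adapted to $\Delta_\nu$ for all $\nu$, with $D_\nu=1$ for $\nu>n$. Let $\rho>0$, and for $m>n$ let $b_m,b'_m\in\Q_p$ be central points of $\Delta_m$ with $|b_m-b'_m|=\rho r_m$. Put $L_m=\Lambda_{b_m}-\Lambda_{b'_m}$ for $m>n$, and $L_\nu=0$ for $\nu\leq n$. Let $e_\nu$ be analytic on $C_\nu$, with $\|e_\nu\|_\nu\leq\epsilon$ for all $\nu$.

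Then there are $\gamma_\nu\in\Q_p$ and analytic functions $G$ on $\Omega$ and $\psi_\nu$ on $\Delta_\nu$ such that
\[G\sqrt S=e_\nu+\gamma_\nu L_\nu+\psi_\nu\sqrt{D_\nu}\quad\text{on }C_\nu,\]
and such that $\rho|\gamma_\nu|$, $\|\psi_\nu\sqrt{D_\nu}\|_\nu$ and $\|G\|_S$ are all at most $A_n\epsilon$.
\end{prop}
\dem Let $2d_\nu=\deg D_\nu$ and put
\[H=\sqrt S\prod_{\nu\leq n}\sqrt{D_\nu},\qquad V=W\prod_{\nu\leq n}(z-z_\nu)^{d_\nu}.\]
On every $C_\nu$, the function $H$ is invertible, $|H|=|V|$, and $H/\sqrt{D_\nu}$ extends to a unit on $\Delta_\nu$. For every polynomial $g$, the norms $\|g/H\|_\nu$ tend to $0$, because $W$ has infinitely many zeros.

We first choose the $\gamma_\nu$. For $g\in\Q_p[z]$ and $m>n$, put $I_m(g)=\Res_m(L_mg/H)$; this sequence tends to $0$. Writing $g/H=\sum_{k\geq0}g_k(z-b_m)^k$ on $\Delta_m$, one finds
\[I_m(g)=\sum_{k\geq0}g_k\frac{(b'_m-b_m)^{k+1}}{k+1}.\]
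If $g$ has no zero in $\Delta_m$, then $|g_0|=\|g/H\|_m\geq|g_k|r_m^k$ for all $k$. As $\rho\leq p^{-3}$, the first term dominates, and $|I_m(g)|=\rho r_m\|g/V\|_m$. Proposition~(\ref{sampling}) thus gives a constant $A_n\geq1$ such that
\[\sup_\nu r_\nu\|g/H\|_\nu\leq\frac{A_n}\rho\sup_{m>n}|I_m(g)|.\]
Hence $\sum_\nu\Res_\nu(e_\nu g/H)$ is a linear form in the sequence $(I_m(g))_m$, of norm at most $A_n\epsilon/\rho$. By Ingleton's Hahn--Banach theorem~\cite{ing}, it extends with the same bound to all sequences in $\Q_p$ that tend to $0$. The dual of this space is the space of bounded sequences. So there are $\gamma_\nu$ with $\rho|\gamma_\nu|\leq A_n\epsilon$ such that $\tilde e_\nu=e_\nu+\gamma_\nu L_\nu$ satisfies
\begin{equation}\label{moments}
\sum_\nu\Res_\nu(\tilde e_\nu g/H)=0\quad\text{for all }g\in\Q_p[z].
\end{equation}
Note that $\|\tilde e_\nu\|_\nu\leq A_n\epsilon$.

The series $J=\sum_\nu(\tilde e_\nu/H)^-$ converges uniformly on $\Omega$, and $J-\tilde e_\nu/H$ extends analytically from $C_\nu$ to $\Delta_\nu$. Put $G=J\prod_{\nu\leq n}\sqrt{D_\nu}$. On $C_\nu$ one has $G\sqrt S=JH$, which has the required form.

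It remains to bound $G$. Since $(z\phi)^-=z\phi^--\Res_\nu\phi$, induction on the degree and~(\ref{moments}) give
\[gJ=\sum_\nu(g\tilde e_\nu/H)^-\quad\text{for all }g\in\Q_p[z].\]
Fix $m>n$, and take for $g$ the quotient of $V$ by the product of the factors $1-z/a$ of $W$ with $|a|>R_m$. Then $|g|=|V|$ on $|z|\leq R_m$. Moreover $|g|\leq|V|$ on every $C_\nu$, as no zero of $W$ has absolute value $R_\nu$ for $\nu\geq1$. Thus $|VJ|\leq A_n\epsilon$ on $\Omega\cap\{|z|\leq R_m\}$.

The functions $G^2S$ and $(VJ)^2$ have the same norm on each $C_\nu$, and the same Gauss norm at the radius $R_m$. The maximum principle gives $\|G\|_S\leq A_n\epsilon$, and the bound on $\psi_\nu\sqrt{D_\nu}=G\sqrt S-\tilde e_\nu$ follows.\findem

\subsection{Surgery}
The next lemma is a rigid analytic form of Schiffer's interior variation.
\begin{lem}\label{surgery}
Let $B_1,\dots,B_k$ be disjoint closed discs of radius $r\in p^{\Z}$, with centers $b_j\in\Q_p$. Let $\Gamma_j=\{|z-b_j|=r\}$ and $U=\{|z-b_j|\geq r\text{ for all }j\}$. Let $g_j$ be analytic on $\Gamma_j$, with $|g_j-z|\leq\epsilon<r$. Then there are automorphisms $\varphi$ of $U$ and $\chi_j$ of $B_j$, moving every point by at most $\epsilon$, such that $\chi_j\circ g_j=\varphi$ on $\Gamma_j$.
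\end{lem}
\dem Consider the Banach space of tuples $(\phi,\phi_1,\dots,\phi_k)$, where $\phi$ is analytic on $U\cup\{\infty\}$ and vanishes at $\infty$, and $\phi_j$ is analytic on $B_j$. By taking principal parts, one sees that sending a tuple to $(\phi-\phi_j)_j$ is an isometric isomorphism onto $\bigoplus_jO(\Gamma_j)$. The map that sends it to $(\phi-\phi_j\circ g_j)_j$ differs from this one by an operator of norm at most $\epsilon/r<1$, so it is also an isometric isomorphism.

Take the preimage of $(g_j-z)_j$, and put $\varphi=z+\phi$ and $\chi_j=z+\phi_j$. The functions $\phi$ and $\phi_j$ are bounded by $\epsilon$ and are $(\epsilon/r)$-Lipschitz, so successive approximation gives analytic inverses of $\varphi$ and $\chi_j$.\findem

Let $\Delta$ be the affine line or a closed disc containing the $B_j$. Let $x$ be meromorphic on $U\cap\Delta$, and let $\Phi_j$ be meromorphic on $B_j$, with $\Phi_j\circ g_j=x$ on $\Gamma_j$. Then $x\circ\varphi^{-1}$ and the $\Phi_j\circ\chi_j^{-1}$ glue to a meromorphic function on $\Delta$. We will say that it is obtained by \emph{inserting} the $\Phi_j$ into $x$.

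\subsection{Configurations}
For the rest of this section, $E,\Theta,X,Y,F,\alpha_0$ denote the objects of section~\ref{tate} for $\varpi=p$. For $|\ell|\leq p^{-2}$, the exponential $e^\ell$ is defined and
\begin{equation}\label{small}
X(e^\ell)=\Xi(\ell^2)/\ell^2,\qquad X(e^\ell)\neq\alpha_0^{\pm1},
\end{equation}
where $\Xi$ is analytic and without zero on the closed disc of radius $p^{-4}$.

\begin{dfn}
A \emph{patch} on $\Delta_\nu$ consists of a nonconstant meromorphic function $y_\nu$ on $\Delta_\nu$, an adapted polynomial $D_\nu$ with simple roots, and an analytic function $\ell_\nu$ on $C_\nu$ with $\|\ell_\nu\|_\nu\leq p^{-2}$, such that:
\begin{itemize}
\item $y_\nu=X(e^{\ell_\nu})$ on $C_\nu$;
\item the odd points of $F(y_\nu)$ are the roots of $D_\nu$;
\item at these roots, $y_\nu$ takes values in $\{\alpha_0,\alpha_0^{-1}\}$ if $\nu=0$, and in $\{0,\infty\}$ if $\nu\geq1$.
\end{itemize}
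\end{dfn}

Let $\delta=p^N$, where $N\geq4$ will be chosen large, and let $\rho=p|\delta|$. For $j=1,2,3$, put $\varpi_j=p(1+\delta)^{j-2}$, $q_j=\varpi_j^2$, $\alpha_j=\alpha_{q_j}$, and
\[b^0_{j,m}=\varpi_j^{n_m}+\varpi_j^{-n_m}-2\qquad(m\geq1).\]
Then $b^0_{2,m}=z_m$. Since $n_m$ is prime to $p$, one has $|(1+\delta)^{n_m}-1|=|\delta|$, so that
\begin{equation}\label{triple}
|b^0_{1,m}-z_m|=|b^0_{3,m}-z_m|=\rho r_m,\qquad|b^0_{1,m}-2z_m+b^0_{3,m}|\leq\rho^2r_m.
\end{equation}

\begin{dfn}
A \emph{configuration} of level $n\geq0$ consists of the following data.
\begin{enumerate}[(i)]
\item Functions $x_1,x_2,x_3\in\M_{\Q_p}$. The function $(x_j-\alpha_j)/(x_j-\alpha_j^{-1})$ has exactly two odd points, one of which is $0$. The odd points of $x_j$ consist of a pair $Z_{j,m}\subset\Delta_m$ for each $m$ with $1\leq m\leq n$.
\item For $\nu\leq n$, a patch $(y_\nu,D_\nu,\ell_\nu)$ on $\Delta_\nu$. For $\nu\geq1$, the set of roots of $D_\nu$ is the disjoint union of $Z_{1,\nu},Z_{2,\nu},Z_{3,\nu}$.
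\item For $m>n$, a number $\gamma_m\in p^3\Z_p$, and double poles $b_{j,m}\in\Q_p$ of $x_j$ with $|b_{j,m}-b^0_{j,m}|\leq|\delta|^2$. We put $D_m=1$ and
\[\ell_m=(1+\gamma_m)\Lambda_{b_{1,m}}-(2+\gamma_m)\Lambda_{b_{2,m}}+\Lambda_{b_{3,m}}.\]
\item Analytic functions $G$ on $\Omega$ and $\psi_\nu$ on $\Delta_\nu$, with $\|G\|_S\leq p^{-2}$ and
\begin{equation}\label{match}
G\sqrt S=\ell_\nu+\psi_\nu\sqrt{D_\nu}\quad\text{on }C_\nu,\text{ for all }\nu\geq0.
\end{equation}
\end{enumerate}
\end{dfn}
In (iii), the three points are distinct and central, $|b_{1,m}-b_{2,m}|=\rho r_m$, and $\|\ell_m\|_m\leq\rho$. By~(\ref{match}), $\|\psi_\nu\sqrt{D_\nu}\|_\nu\leq p^{-2}$ for all $\nu$.

\begin{lem}\label{start}
If $N$ is large enough, there is a configuration of level $0$ in which $D_0$ has degree $4$ and vanishes at $0$, and $y_0$ takes both values $\alpha_0,\alpha_0^{-1}$ at roots of $D_0$.
\end{lem}
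\dem Define $x_j$ by $x_j(\xi+\xi^{-1}-2)=X_{q_j}(\varpi_j\xi)$. By lemma~(\ref{fold}), $x_j$ has no odd point, and the odd points of $(x_j-\alpha_j)/(x_j-\alpha_j^{-1})$ are $0$ and $-4$. As $n_m$ is odd, $b_{j,m}=b^0_{j,m}$ is a double pole of $x_j$.

Let $\kappa=\Theta(p)$, so that $\kappa^2=\alpha_0$, and put $y_0=(\kappa+z/\delta^2)^2$. The odd points of $F(y_0)$ are the four points $\delta^2(\pm\kappa^{\pm1}-\kappa)$. Let $D_0$ be the monic quartic with these roots; it is adapted for large $N$. The function $1/\Theta(e^\ell)$ has a simple zero at $\ell=0$. So, for large $N$, the equation $\Theta(e^{\ell_0})=\kappa+z/\delta^2$ has a solution on $C_0$ with $\|\ell_0\|_0=O(\rho^2)$. This gives a patch on $\Delta_0$.

Put $e_0=\ell_0$ and $e_m=\Lambda_{b_{1,m}}-2\Lambda_{b_{2,m}}+\Lambda_{b_{3,m}}$. By~(\ref{triple}), $\|e_m\|_m\leq\rho^2$. Apply proposition~(\ref{linear}) with $n=0$, $b_m=b_{1,m}$ and $b'_m=b_{2,m}$. Since $A_0$ does not depend on $N$, we obtain~(\ref{match}) with $\|G\|_S=O(\rho^2)$ and $\sup|\gamma_m|=O(\rho)$. The required bounds hold for large $N$.\findem

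We now fix such an $N$.

\begin{prop}\label{step}
Given a configuration of level $n$ and $\epsilon>0$, there is a configuration of level $n+1$ with the same patch on $\Delta_0$ and the following properties.
\begin{itemize}
\item On $|z|\leq R_n$, each new $x_j$ is the old one composed with an automorphism of this disc that moves points by at most $\epsilon$.
\item For $1\leq\nu\leq n$, the new $y_\nu$ and $\ell_\nu$ are the old ones composed with an automorphism of $\Delta_\nu$ that moves points by at most $\epsilon$.
\item $G$ changes by at most $\epsilon$ for $\|\ \|_S$, and $\psi_0,\dots,\psi_n$ change by at most $\epsilon$ for the supremum norm.
\end{itemize}
\end{prop}
\dem Put $m=n+1$. Suppose that we alter the data, keeping $D_\nu=1$ for $\nu>m$, in such a way that the errors
\[e_\nu=\ell_\nu+\psi_\nu\sqrt{D_\nu}-G\sqrt S\]
are uniformly small. Then proposition~(\ref{linear}), for the integer $m$, restores~(\ref{match}) by adding small terms to $G$, to the $\psi_\nu$, and to the $\gamma_\nu$ with $\nu>m$. The constant $A_m$ does not depend on the alteration. We will use this twice.

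\medskip
\emph{Making the exponents integral.} The integers divisible by $4p(p-1)$ are dense in $4p\Z_p$, which contains $p^3\Z_p$. Replace $\gamma_m$ by such an integer, very close to it, and restore~(\ref{match}). Put $b_j=b_{j,m}$, $(c_1,c_2,c_3)=(1+\gamma_m,-2-\gamma_m,1)$, and
\[u=e^{\psi_m}\prod_{j=1}^3(z-b_j)^{c_j}.\]
This function is meromorphic on $\Delta_m$ and invertible outside the $b_j$. Since $\sum c_j=0$, it equals $\exp(G\sqrt S)$ on $C_m$.

\medskip
\emph{Creating the odd points.} Take disjoint closed discs $B_j$ with centers $b_j$ and a common small radius $r\leq|\delta|^2$. For $r$ small enough there are analytic isometries $t_j,\tau_j$ from $B_j$ onto $\{|t|\leq r\}$, vanishing at $b_j$ with derivative $1$, and $v_j,v'_j\in\Q_p^*$, such that
\[u=v_jt_j^{c_j},\qquad x_j=v'_j\tau_j^{-2}\quad\text{on }B_j,\qquad|v'_j|r^{-2}>\max(|\alpha_j|,|\alpha_j|^{-1}).\]
The integers $c_1$, $c_2/2$ and $c_3$ are prime to $2p(p-1)$. The corresponding power maps are therefore bijective on $\Q_p^*/p^{4\Z}\simeq\Z/4\Z\times\Z_p^*$. So there are arbitrarily small $\eta_j\in\Q_p^*$ with
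\[v_j^2\eta_j^{c_j}\in p^{4\Z}.\]
From now on $r$ is fixed, and all limits refer to $\eta_1,\eta_2,\eta_3\to0$ through such values.

Let $\Phi_j$ be the function of lemma~(\ref{fold}) for $v_j,\eta_j,c_j$ and $q=p^2$. Insert the three functions $\Phi_j\circ t_j$ into $X(u)$, using the maps $g_j$ defined by $t_j\circ g_j=t_j+\eta_j/t_j$. We obtain a meromorphic function $y_m$ on $\Delta_m$. It has a pair of simple zeros or poles in each $B_j$, and elsewhere it takes the branch values only with even multiplicity. It is thus a patch, for the function $(G\sqrt S)\circ\varphi^{-1}$ on $C_m$, which tends to $G\sqrt S$.

Next, insert $v'_j/(\tau_j^2-4\eta_j)$ into $x_j$ on $B_j$, using the map $g'_j$ defined by $\tau_j\circ g'_j=\tau_j(1+4\eta_j/\tau_j^2)^{1/2}$. Then translate the variable, so that the image of the point $0$ comes back to $0$. The double pole $b_j$ has become a pair $Z_{j,m}$ of simple poles, and the inserted function takes none of the values $0,\alpha_j^{\pm1}$. Elsewhere $x_j$ has only been composed with a map that tends uniformly to the identity. Transport the pairs $Z_{j,\nu}$ ($\nu\leq n$) and the poles $b_{j,\nu}$ ($\nu>m$) accordingly. Conditions (i) and (iii) now hold at level $m$.

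\medskip
\emph{Matching the odd points.} Both $Z_{j,m}$ and the pair of odd points of $y_m$ in $B_j$ are images of $\pm2\sqrt{\eta_j}$ under power series over $\Q_p$. These series converge uniformly on $|t|\leq r$ to series of the form $b_j+t+O(t^2)$. Separating even and odd terms, one can write each pair as $a\pm2a'\sqrt{\eta_j}$, with $a,a'\in\Q_p$, $a\to b_j$ and $a'\to1$. So some affine map over $\Q_p$, tending to the identity, carries the first pair onto the second. For $1\leq\nu\leq n$, there is likewise such an affine map from the new $Z_{j,\nu}$ onto the old one.

For $1\leq\nu\leq m$, let $\sigma_\nu\in\Q_p[z]$ be the polynomial of degree at most $5$ that agrees on each of the three pairs $Z_{j,\nu}$ with the corresponding affine map. The monic quadratics that define these pairs converge to pairwise coprime polynomials. By the Chinese remainder theorem, $\sigma_\nu\to z$. In particular $\sigma_\nu$ is eventually an automorphism of $\Delta_\nu$ that preserves $C_\nu$. Compose the patch on $\Delta_\nu$ with $\sigma_\nu$, and let $D_\nu$ be the monic polynomial whose roots are the three pairs. Now (ii) holds at level $m$.

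Finally, replace $\psi_m$ by $0$. The error $e_0$ is zero, and $e_1,\dots,e_m$ tend to $0$. For $\nu>m$, $\|e_\nu\|_\nu$ is at most the displacement of the points $b_{j,\nu}$, which tends to $0$ uniformly in $\nu$. We can therefore restore~(\ref{match}), and all the changes are as small as required when the $\eta_j$ are small enough.\findem

\subsection{End of the proof of theorem~(\ref{parity})}
Start from lemma~(\ref{start}) and apply proposition~(\ref{step}) repeatedly, with $\epsilon=p^{-n-1}$ at level $n$. On each fixed disc, the successive automorphisms are eventually defined and are isometries, and their composites converge to an automorphism. So the functions $x_j$ and the patches have limits, with the same multiplicities. The $\psi_\nu$ converge, and $G$ converges on every $\Omega\cap\{|z|\leq R_m\}$ by the maximum principle. The limit satisfies (i), (ii) and (iv) with $n=\infty$.

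\medskip
We now glue the patches. Let $\mathcal Y_\nu$ be the smooth double covering $w^2=D_\nu(z)$ of $\Delta_\nu$, and $\iota$ its involution. On $\Delta_\nu$ one can write $F(y_\nu)=D_\nu Q^2\varepsilon$, with $Q$ a rational function and $\varepsilon$ a unit. On $C_\nu$, $\varepsilon$ is the square of the unit $\varepsilon_1=Y(e^{\ell_\nu})/(Q\sqrt{D_\nu})$.

A unit on $C_\nu$ is, in a unique way, the product of a power of $z-z_\nu$, a unit on $\Delta_\nu$, and a unit on $\{|z-z_\nu|\geq r_\nu\}\cup\{\infty\}$ with value $1$ at $\infty$ (Motzkin's factorization~\cite{mot}). By uniqueness, the first and third factors of $\varepsilon_1$ are trivial. So $\varepsilon_1$ extends to $\Delta_\nu$.

Hence $(X,Y)=(y_\nu,Q\varepsilon_1w)$ defines a map $P_\nu:\mathcal Y_\nu\to E$. It satisfies $P_\nu\circ\iota=P_\nu^{-1}$, and it equals $e^{\ell_\nu}$ on the sheet $w=\sqrt{D_\nu}$ over $C_\nu$. Since $|\psi_\nu w|\leq p^{-2}$ on $\mathcal Y_\nu$, we can put
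\[\tilde P_\nu=P_\nu\cdot\exp(\psi_\nu w).\]
Again $\tilde P_\nu\circ\iota=\tilde P_\nu^{-1}$, so $X\circ\tilde P_\nu$ descends to $\Delta_\nu$. By~(\ref{match}) and~(\ref{small}), it agrees on $C_\nu$ with $\Xi(G^2S)/(G^2S)$, which is defined on all of $\Omega$. Together they give a map $x_0$ from the affine line to $\mathbf P^1$. It has the same value as $y_\nu$ at each root of $D_\nu$. In particular it takes the values $\alpha_0$ and $\alpha_0^{-1}$, so it is a nonconstant element of $\M_{\Q_p}$.

\medskip
Let us find its odd points. On $\Omega$, they are those of $S$, and $x_0$ omits $\alpha_0^{\pm1}$. On $\Delta_\nu$, outside the roots of $D_\nu$, the function $x_0$ factors locally through $X$, so it takes the branch values with even multiplicity. Above a root of $D_\nu$, choose local parameters of $\mathcal Y_\nu$ and $E$ on which the involutions act by $-1$. Then $\tilde P_\nu$ is an odd power series, so $x_0$ takes its value at this root with odd multiplicity.

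Therefore the odd points of $x_0$ are those of $s$ together with the roots of the $D_m$, $m\geq1$. These roots are exactly the odd points of $x_1x_2x_3$. So $sx_0x_1x_2x_3$ is a constant times a square.

Moreover, the odd points of $(x_0-\alpha_0)/(x_0-\alpha_0^{-1})$ are the four roots of $D_0$. With (i), this gives for $j=0,\dots,3$
\[\frac{x_j-\alpha_j}{x_j-\alpha_j^{-1}}=a_j(z)h_j^2,\]
where $h_j\in\M_{\Q_p}$, and $a_j\in\Q_p[z]$ has degree at most $4$ and a simple root at $0$. Since
\[(a_jh_j^2-1)(a_jh_j^2-\alpha_j^2)=\frac{(1-\alpha_j^2)^2}{\alpha_j}\cdot\frac{x_j}{(x_j-\alpha_j^{-1})^2},\]
the relation $\mathcal R(z,s)$ holds with $\lambda_j=\alpha_j^2$.\findem

\section{The ring of entire functions is diophantine}
\subsection{Case of one variable}
\begin{thm}\label{main}
There is a finite system of polynomial equations $P_i(f,g_1,\dots,g_N)=0$ with coefficients in $\Z$ such that, for every prime $p$, every complete valued field $K$ containing $\Q_p$ and every $f\in\M_K$, the system has a solution $g_1,\dots,g_N\in\M_K$ if and only if $f$ is entire.
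\end{thm}
\dem We will show that $f$ is entire if and only if either $f\in K$, or there are a separable cubic $F\in K[T]$, functions $x,y\in\M_K$ with $y\neq0$, and, for $k=3,\dots,11$, constants $\beta_k,\beta'_k\in K$ and functions $t_k\in\M_K$, such that
\begin{gather*}
(f^2-4)y^2=F(x),\qquad(k^2-4)\beta_k'^2=F(\beta_k)\neq0,\\
x=\beta_k+\beta'_k(f-k)+t_k(f-k)^2,\qquad\mathcal R\big(f-k,\,1+(f-k)t_k^2\big).
\end{gather*}
By corollary~(\ref{const}), this condition is diophantine, uniformly in $p$ and $K$.

If a nonconstant $f$ satisfies it, then $t_k$ is regular at the simple zeros of $f-k$ by lemma~(\ref{regular}), and $f$ is entire by proposition~(\ref{criterion}).

Conversely, composition with a nonconstant $f\in\A_K$ is a field embedding of $\M_{\Q_p}$ into $\M_K$ which fixes $\Q_p$ and sends $z$ to $f$. So it is enough to treat the case $f=z$, $K=\Q_p$.

Take $\varpi=p^{4p}$, $q=\varpi^2$ and $F=F_q$. Define $\wp\in\M_{\Q_p}$ by $\wp(\xi+\xi^{-1})=X_q(\xi)$. The equation $Y_q^2=F(X_q)$ becomes $(z^2-4)\wp'^2=F(\wp)$. If $\xi+\xi^{-1}=k$, then $|\xi|=1$ and $\xi\neq\pm1$, so $\wp(k)$ is not a branch value. Put $x=\wp$, $y=\wp'$, $\beta_k=\wp(k)$ and $\beta'_k=\wp'(k)$. After a translation of the variable, it remains to check $\mathcal R(z,s)$ for
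\[s=1+zt^2,\qquad t=\frac{\wp(k+z)-\beta_k-\beta'_kz}{z^2}.\]
The function $t$ is regular at $0$, so $s(0)=1$. The poles of $t$ are the points $q^i+q^{-i}-k$, $i\geq0$, and they have order at most $2$. Thus $sW^2$ is entire for
\[W=\prod_{i\geq0}\Big(1-\frac z{q^i+q^{-i}-k}\Big)^2.\]
Outside the unit disc, $W$ has two zeros on each circle $|z|=p^{8pi}$, $i\geq1$, and no other. This gives condition (b) of theorem~(\ref{parity}). On $|z|=p^n$ with $n$ odd and positive, $|\wp(k+z)|=1$ by~(\ref{normone}), so that $|s-1|=O(p^{-n})$. This gives condition (a), and theorem~(\ref{parity}) applies.\findem

\subsection{Case of several variables}
\begin{cor}\label{several}
For every $d\geq1$, the system of theorem~(\ref{main}) defines the ring of entire functions in $d$ variables over $K$ inside its field of fractions.
\end{cor}
\dem If $f$ is entire and nonconstant, compose with $f$ a solution of the system for the function $z$. If $f$ is constant, use a solution in the first variable.

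Conversely, suppose that the system has a solution. We may assume $K$ algebraically closed. Let $h$ be a common denominator of $f,g_1,\dots,g_N$; after a translation, $h(0)\neq0$. For $v$ in the closed unit polydisc, restriction to the line $z\mapsto zv$ gives a solution in $\M_K$. So $f(zv)$ is entire, and
\[|f(zv)|_r\leq|(hf)(zv)|_r/|h(0)|\leq M(r),\]
with $M(r)$ independent of $v$. The homogeneous part of degree $k$ of the Taylor series of $f$ therefore has Gauss norm at most $M(r)r^{-k}$, for every $r$. Thus $f$ is entire.\findem

\subsection{Definitions that use the variable}
Theorem~(\ref{main}) transfers to $\M_K$ every existential definition made in $\A_K$. For instance, the argument of Denef~\cite{den} and of Lipshitz and Pheidas~\cite{lp} now applies to the field.

\begin{cor}\label{hten}
If coefficients in $\Z[z]$ are allowed, then the set of functions that vanish at $0$ and the set $\Z$ are diophantine in $\M_K$. In particular no algorithm decides whether a system of polynomial equations over $\Z[z]$ has a solution in $\M_K$.
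\end{cor}
\dem A meromorphic function vanishes at $0$ if and only if it is of the form $zg/(1+zh)$ with $g$ and $h$ entire.

Let $g,h$ be entire with $g^2-(z^2-1)h^2=1$, and put $z=(\xi+\xi^{-1})/2$. Then $g+h(\xi-\xi^{-1})/2$ is a unit on $\mathbf G_m$, hence a monomial, and $\xi\mapsto\xi^{-1}$ changes it into its inverse. So it equals $\pm\xi^n$ with $n\in\Z$, and $h(1)=\pm n$. Every $\xi^n$ arises in this way. Thus $\Z$ is the set of $c\in K$ such that $(h-c)/(z-1)$ is entire for some such pair $(g,h)$. The last assertion follows from the unsolvability of Hilbert's tenth problem over $\Z$~\cite{mat}.\findem

\appendix
\section{A sampling inequality}
We still have to prove the estimate used in proposition~(\ref{linear}). By condition (b), $W$ has on average at most one zero for every two circles $|z|=R_m$. If a polynomial had a zero on each of many consecutive circles, it would thus outgrow $W$. We keep the notation of section~\ref{prelim}.

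\begin{prop}\label{sampling}
Let $n\geq0$ and $V=W\prod_{\nu\leq n}(z-z_\nu)^{d_\nu}$, with $0\leq d_\nu\leq3$. There is a constant $A_n$ such that, for every nonzero polynomial $g$, there exists $m>n$ for which $g$ has no zero on $|z|=R_m$ and
\[\sup_\nu r_\nu\|g/V\|_\nu\leq A_n\,r_m\|g/V\|_m.\]
\end{prop}
\dem For a given $n$ there are finitely many $V$, so we may fix one. For $m>n$, put
\[h(m)=\log_p\big(r_m|g|_{R_m}/|V|_{R_m}\big).\]
Since $V$ has no zero on $|z|=R_m$, one has $r_m\|g/V\|_m\leq p^{h(m)}$, with equality if $g$ has no zero on this circle. As $h(m)\to-\infty$, the function $h$ attains its maximum at some $m_0>n$. For $\nu\leq n$, $\|g\|_\nu\leq|g|_{R_{n+1}}$. So the supremum to be bounded is at most $p^{h(m_0)}$ times a constant independent of $g$.

Write $N_g(m)=N(g,R_m)$ and $N_V(m)=N(V,R_m)$. The slopes of the Gauss norms give
\begin{equation}\label{slopes}
1+N_g(m)-N_V(m+1)\leq\frac{h(m+1)-h(m)}{2p}\leq1+N_g(m+1)-N_V(m),
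\end{equation}
and condition (b) gives $N_V(m+k)-N_V(m)\leq k/2+A$ for $m>n$.

If $m_0=n+1$, then $N_g(m_0)-N_V(m_0)\geq-N_V(n+1)$. Otherwise $h(m_0)\geq h(m_0-1)$, and the right inequality of~(\ref{slopes}) gives $N_g(m_0)-N_V(m_0)\geq-A-2$. In both cases the left inequality provides a constant $B>0$, independent of $g$, such that for all $k\geq0$
\begin{equation}\label{increment}
\frac{h(m_0+k+1)-h(m_0+k)}{2p}\geq N_g(m_0+k)-N_g(m_0)-\frac k2-B.
\end{equation}

Fix an integer $L>4B$. Suppose that $g$ has a zero on each circle $|z|=R_m$ with $m_0<m\leq m_0+L$. Then the right side of~(\ref{increment}) is at least $k/2-B$ for $0\leq k\leq L$. Summing, one gets
\[h(m_0+L+1)-h(m_0)\geq2p(L+1)(L/4-B)>0,\]
which contradicts the choice of $m_0$. So one of these circles, of index $m$ say, contains no zero of $g$. By~(\ref{increment}) again, $h(m)\geq h(m_0)-2pL(L/2+B)$, and this proves the proposition.\findem

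\end{document}
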